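\documentclass[a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\cX}{\mathcal X}
\newcommand{\CC}{\mathfrak C}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\eps}{\varepsilon}

\title{The Limits of Over-Parametrization:\\ The Cost of Fitting Gaussian Mixtures with Particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Particle methods estimate a mixture of $k$ Gaussians by a discrete mixing measure that may have far more than $k$ atoms. We study the running time that any such method needs when the data follow the model exactly and the covariance is the identity. No bound is placed on the number of particles. Under the randomized exponential time hypothesis we prove three results. $\mathrm{(i)}$ Polynomial time is impossible even for total variation error $0.99$, although the density itself can be learned in polynomial time on the same instances. $\mathrm{(ii)}$ For means in the unit ball, dimension at most $k$ and error $1/k$, time $k^{\Omega(\log k/\log\log k)}$ is necessary, and a new multiscale algorithm runs in time $k^{O(\log k)}$. $\mathrm{(iii)}$ If only $k^A$ samples are available, for a large constant $A$, the optimal time for the latter problem is $\exp(k^{\Theta(1/A)})$. It follows from the same construction that solving the Beurling LASSO on well-specified data in dimension $d$ takes time $\exp(d^{1-o(1)})$.
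\end{abstract}

\section{Introduction}

\subsection{Sparse optimization on measures for mixture models}

For a probability measure $\mu$ on $\R^d$, write $P_\mu:=\mu\star\mathcal N(0,I_d)$. We observe independent samples $X_1,X_2,\dots$ from $P_{\bar\mu}$, where
\[
\bar\mu=\sum_{j=1}^k\bar\omega_j\delta_{\bar t_j},\qquad \bar t_j\in\cX:=\bar B(0,R),\qquad R\ge1 .
\]
The weights may vanish and the means need not be separated. We say that an algorithm \emph{fits the mixture to error $\eps$} if, given $(d,k,R,\eps)$ and access to samples, it returns a probability measure $\nu=\sum_{i=1}^p\omega_i\delta_{t_i}$ on $\R^d$ such that
\begin{equation}\label{eq:fit}
d_{\TV}(P_\nu,P_{\bar\mu})\le\eps\qquad\text{with probability at least }2/3 .
\end{equation}
The algorithm chooses the number $p$ of particles freely. Thus \eqref{eq:fit} is a weak form of proper learning. It is the task addressed by over-parametrized EM, by discretized nonparametric maximum likelihood and by particle gradient descent.

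\paragraph{The Beurling LASSO}
The last of these methods works with a convex criterion on measures \cite{supermix,fastpart}. Let $\HH$ be the reproducing kernel Hilbert space of $\kappa(x,x')=(1+2/d)^{d/2}e^{-\|x-x'\|^2/2d}$. With $Z\sim\mathcal N(0,I_d)$, put $\varphi_t=\E\,\kappa(t+Z,\cdot)$, $\Phi\nu=\int\varphi_t\,d\nu(t)$ and $y=\frac1n\sum_{i\le n}\kappa(X_i,\cdot)$. The Beurling LASSO (BLASSO) minimizes
\begin{equation}\label{eq:J}
J(\nu)=\tfrac12\|y-\Phi\nu\|_\HH^2+\lambda\|\nu\|_{\TV}
\end{equation}
over signed measures. This is the mixture example of \cite[Section 3.1]{fastpart}, with a smoothing kernel of variance $d$ and features of norm one. A Gaussian integral gives
\begin{equation}\label{eq:K}
\langle\varphi_t,\varphi_{t'}\rangle_\HH=e^{-\|t-t'\|^2/2b^2},\qquad b^2:=d+2 .
\end{equation}
Since $\kappa(x,x)\le e$, we also have, for probability measures $\nu$,
\begin{equation}\label{eq:mmd}
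\|\Phi(\nu-\bar\mu)\|_\HH\le4\,d_{\TV}(P_\nu,P_{\bar\mu}),\qquad \E\|y-\Phi\bar\mu\|_\HH^2\le e/n .
\end{equation}

\subsection{Particle methods and their known cost}

Conic particle gradient descent converges globally when the particles initially fill the domain, under conditions given in \cite{CB18,Chizat22}. Its stochastic version, the FastPart algorithm of De Castro, Gadat and Marteau \cite{fastpart}, has cheap iterations, but its global guarantee needs about $\eps^{-d}$ particles. Their birth and death variant \cite{fsp} starts from few particles, and the dimension reappears in the rate $(\log K/K)^{1/(2(2+d))}$ after $K$ iterations. For arbitrary features and observations this cost is unavoidable, because the framework contains non-convex optimization \cite{Chizat22}. That argument leaves open the case of statistical interest, in which the features are Gaussian and the data come from a sparse mixture.

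In that case $\widetilde O(kd/\eps^2)$ samples suffice if computation is free \cite{Ashtiani}. The fastest algorithm that we know for \eqref{eq:fit}, when $k$ is large, is due to Diakonikolas and Kane \cite{DK20}. It runs in time $\poly(dk/\eps)+(k/\eps)^{O(\log^2k)}$, and its authors regarded polynomial time as a plausible conjecture. They later obtained polynomial time for $R=O(\sqrt{\log k})$, with an estimator built from a Hermite expansion that is not a mixture \cite{DK24}. See also \cite{DoDao} for polynomial-time density estimation, and \cite{HeCheng} for proper estimation with fixed $k$. The known hardness results concern likelihood maximization on adversarial data \cite{TD18}, or components that are far from spherical \cite{DKS17,CLWE}. It is noted in \cite{DK24} that no formal evidence of hardness was available for spherical mixtures.

We show that no algorithm returning particles can run in polynomial time, and we give an algorithm that nearly matches our lower bounds.

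\medskip
Sections \ref{s:algo} and \ref{s:main} state the algorithm and the main results. Section \ref{s:rationale} explains the constructions, and Section \ref{s:blasso} applies them to the BLASSO. The proofs are in Section \ref{s:proofs}, with two standard tools in Appendix \ref{s:app}.

\subsection{A multiscale particle algorithm}\label{s:algo}

Algorithm \ref{algo} replaces the initial grid of \cite{fastpart} by random particles computed from the moments of order at most $2m$. Each particle is obtained by halving a search radius repeatedly. We write $\psi(t)=(1,t)^{\otimes m}$, $A_{c,\rho}(x_0,x)=(\rho x_0,x-x_0c)$, and $\pi_\cX$ for the projection on $\cX$. The routine \textsc{Guess} is defined in Lemma \ref{lem:guess}.

\begin{algorithm}[h]
\caption{Multiscale particle fitting}\label{algo}
\begin{algorithmic}[1]
\Require order $m$, resolution $\eta=\eps/20$, number of particles $p$, $\bar d=\min(d,k)$
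\State Estimate $\int tt^\top d\bar\mu$. Let $V\simeq\R^{\bar d}$ be spanned by its $\bar d$ leading eigenvectors.
\State From new samples projected on $V$, estimate the mean of $\psi\psi^\top$ under the projected mixing measure. Let $W$ be spanned by its $k$ leading eigenvectors (all of them if there are fewer).
\For{$i=1,\dots,p$}
\State $c\gets0$, $\rho\gets R$
\While{$\rho>\eta$}
\State $(\hat u_0,\hat u')\gets\textsc{Guess}(A_{c,\rho}^{\otimes m}W)$
\State If $\hat u_0\ge1/2$, set $c\gets\pi_\cX(c+\rho\hat u'/\hat u_0)$. In all cases set $\rho\gets\rho/2$.
\EndWhile
\State $t_i\gets c$
\EndFor
\State Fit the weights of $t_1,\dots,t_p$ on new samples by the multiplicative updates of Lemma \ref{lem:weights}.
\end{algorithmic}
\end{algorithm}

\subsection{Main results}\label{s:main}

Our lower bounds apply to probabilistic Turing machines that read the binary digits of the samples and return rational weights and positions. Our upper bound counts arithmetic operations on real numbers. We use the randomized exponential time hypothesis, which may be stated in terms of the number of clauses by the sparsification lemma \cite{IPZ,Dell}.

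\medskip\noindent
\textbf{Assumption $(\mathbf{A}_{\mathrm{ETH}})$.} \emph{No randomized algorithm with bounded error decides the satisfiability of 3-CNF formulas with $N$ clauses in time $2^{o(N)}$.}

\subsubsection{Hardness at constant error}

\begin{theorem}\label{thm:const}
Assume $(\mathbf{A}_{\mathrm{ETH}})$. There is $c>0$ such that no algorithm fits the mixture to error $0.99$ in time $k^{c\sqrt{\log\log k}}$ for all large $k$. For every $\delta>0$, this remains true under the restrictions $R=\sqrt{\log k}$ and $d\le(\log k)^{1+\delta}$.
\end{theorem}

\begin{remark}
On these instances the density can be learned to any error $\eps$ in time $\poly(k/\eps)$ \cite{DK24}. The obstruction is therefore the search for the particles. In particular, a density estimate for a Gaussian location mixture cannot be converted efficiently into a mixing measure.
\end{remark}

\subsubsection{Hardness at small error}

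\begin{theorem}\label{thm:small}
Consider the task of fitting the mixture to error $1/k$ when $R=1$ and $d\le k$.
\begin{enumerate}
\item[(i)] It cannot be done in time $\poly(k)$ unless $\mathsf{NP}=\mathsf{RP}$.
\item[(ii)] Under $(\mathbf{A}_{\mathrm{ETH}})$, it cannot be done in time $k^{c\log k/\log\log k}$.
\item[(iii)] Under $(\mathbf{A}_{\mathrm{ETH}})$, for every integer $A\ge1$, it cannot be done with $k^A$ samples in time $\exp(k^{c/A})$.
\end{enumerate}
Here $c>0$ is an absolute constant, and the bounds are understood for all large $k$.
\end{theorem}

\subsubsection{A nearly matching upper bound}

\begin{theorem}\label{thm:algo}
Let $k\ge2$, $\eps\le1/2$ and $1\le m\le\log_2(2k)$, and put $B=2m\bar dR/\eps$. Algorithm \ref{algo} fits the mixture to error $\eps$ with
\[
p=(R/\eps)^{O(mk^{1/m})}\ \text{ particles and }\ \poly(d)\,B^{O(mk^{1/m})}\ \text{ operations.}
\]
If $R=O(1)$, it uses only $\poly(d,k)\,B^{O(m)}$ samples.
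\end{theorem}

With $m=\lceil\log_2k\rceil$ the cost is $\poly(d)(kR/\eps)^{O(\log k)}$. For $R\le\poly(k/\eps)$ this improves the exponent $\log^2k$ of \cite{DK20}, whose result needs no bound on $R$. It matches Theorem \ref{thm:small}(ii) up to the factor $\log\log k$ in the exponent. On the instances of Theorem \ref{thm:const}, the same choice gives time $k^{O(\log\log k)}$.

In the setting of Theorem \ref{thm:small}, a constant $m$ gives $k^{O(m)}$ samples and time $\exp(k^{O(1/m)})$. Hence the trade-off in part (iii) is optimal up to constants in the exponents.

\begin{remark}
The hard mixtures have strongly overlapping components and possibly unequal weights. The lower bounds do not concern well-separated mixtures, nor estimators whose components have a covariance smaller than $I_d$. We do not close the gaps between $\sqrt{\log\log k}$ and $\log\log k$, or between $\log k/\log\log k$ and $\log k$.
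\end{remark}

\section{Rationale of the constructions}\label{s:rationale}

\subsection{Hiding a satisfying assignment behind Gaussian noise}

A reduction has to supply samples from a mixture whose means it does not know. We place the means at points $a\xi$, where $a$ is small and $\xi\in\{\pm1\}^d$ is a random encoding of a satisfying assignment. One sample then carries information on a few coordinates of $\xi$ only. If the law of any few coordinates is computable without the assignment, the samples can be simulated. If the validity of $\xi$ can be checked three coordinates at a time, any measure that fits the data must have an atom from which the assignment can be read.

To reach constant error, the encoding must have almost linear length, and must resist almost linearly many probes and almost linearly many violated checks. The next proposition provides this.

\begin{proposition}\label{prop:enc}
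There is an absolute constant $C_0>1$ with the following property. Let $\ell\ge2$, let $s\ge C_0^\ell$ be an even integer, and put $d=s^{\ell+5}$ and $D_0=s^{\ell-1}$. From a 3-CNF formula with at most $s^\ell$ clauses one can compute, in time $\poly(d)$, at most $d$ constraints on $\xi\in\{\pm1\}^d$ such that each constraint involves at most three coordinates, each coordinate occurs in at most $s^5$ constraints, and:
\begin{enumerate}
\item[(R)] From any $\xi$ violating at most $D_0$ constraints, a satisfying assignment of the formula can be computed in time $\poly(d)$.
\item[(P)] If the formula is satisfiable, there is a law $\pi$ on the solutions of the constraints whose marginal on any set $S$ of at most $D_0$ coordinates can be sampled in time $\poly(d)$, given only the formula and $S$.
\end{enumerate}
\end{proposition}

This is a form of zero-knowledge probabilistically checkable proof \cite{KPT,GOS}. We did not find these parameters in the literature, so we give a full proof. Its ingredients come from secure computation: views of virtual parties as a proof \cite{IKOS}, packed secret sharing \cite{FY}, bivariate checks \cite{BGW}, routing networks \cite{DIK}, and the recursive replacement of a party by a committee \cite{HM}. The reduction of noisy observations to random probes follows \cite{DDF}. Locally simulatable proofs were used for the hardness of a quantum marginal problem in \cite{BG}, and sample--time trade-offs for PAC learning were derived from worst-case assumptions in \cite{BKST}.

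\subsection{Locating the means one scale at a time}

As in \cite{DK20}, we find a $k$-dimensional space $W$ that nearly contains each $\psi(\bar t_j)$, cover the set of points with this property, and then fit weights. The covering step is new. After recentring, it suffices to locate a mean up to a constant fraction of the current radius. We regard the projector on $W$ as a prior that gives the mean a weight of order $1/k$, and we contract one tensor factor at a time against a Gaussian vector, in the spirit of \cite{BKS}. At each step, either the mean is close to a known subspace of dimension $O(k^{1/m})$, or its weight has a fair chance of growing by a factor $5k^{1/m}$. The second case cannot occur $m$ times.

\section{An example from unsupervised learning: the Beurling LASSO}\label{s:blasso}

Let $\bar\mu$ have at most $n^{1/6}$ atoms in the unit ball, and form \eqref{eq:J} from $n$ samples of $P_{\bar\mu}$ with $\lambda=n^{-1/2}$. Call an algorithm a \emph{solver} if it returns, with probability at least $2/3$, a finitely supported signed measure $\nu$ with
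\begin{equation}\label{eq:solver}
J(\nu)\le J(\bar\mu)+\lambda^2 .
\end{equation}
Any algorithm that minimizes $J$ over the measures on $\cX$ to accuracy $\lambda^2$ is a solver.

\begin{theorem}\label{thm:blasso}
There is an absolute constant $C$ such that, for $n=d^C$, no solver runs in time $\poly(d)$ unless $\mathsf{NP}=\mathsf{RP}$. Under $(\mathbf{A}_{\mathrm{ETH}})$, no solver runs in time $\exp(d^{1-\delta})$, for any fixed $\delta>0$.
\end{theorem}

Thus the exponential dependence on $d$ in \cite{fastpart,fsp} cannot be substantially reduced by another initialization, birth rule or choice of step sizes, even on well-specified Gaussian data.

\section{Proof of the main results}\label{s:proofs}

Throughout, $\CC$ denotes an absolute constant that may vary between occurrences.

\subsection{Proof of Proposition \ref{prop:enc}}

Fix a field $\F$ of characteristic two with $7s\le|\F|<14s$, and disjoint sets $H,L\subset\F$ with $|H|=s$ and $|L|=6s$. In this proof, ``efficiently'' means in time $\poly(d)$.

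A \emph{network} on a box $A_1\times\dots\times A_\ell$ consists of variables with values in $\F$ and of equations. Each vertex of the box has $c_0$ \emph{private} variables. For each direction $j$, each ordered pair $(x,x')$ of vertices that agree outside coordinate $j$ carries $c_j$ variables called \emph{labels}; we allow $x=x'$. The \emph{view} of $x$ lists its private variables and the labels of all pairs $(x,x')$ and $(x',x)$. Each vertex has a list of equations of degree at most two in its view. The network has \emph{width} $w$ if $w\ge s$ and all views and lists have at most $w$ entries.

For $j=0,\dots,\ell$ we construct a network $\Sigma_j$ on $L^j\times H^{\ell-j}$, of width $100^j\cdot16\ell s$. The \emph{fibre} of $u\in L^j$ is $\{u\}\times H^{\ell-j}$. A fibre is \emph{bad} for an assignment if an equation at one of its vertices fails. We maintain two properties.
\begin{enumerate}
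\item[(R$_j$)] Any assignment with fewer than $(s/2)^j$ bad fibres efficiently yields a satisfying assignment of the formula.
\item[(P$_j$)] If the formula is satisfiable, $\Sigma_j$ has a random solution for which the joint view of any family of fewer than $(s/2)^j$ fibres can be sampled efficiently from the formula alone.
\end{enumerate}

\medskip\noindent\underline{Step 1: The network $\Sigma_0$.}
Repeating clauses and literals if needed, place one clause with three literals at each vertex of $H^\ell$. The vertex holds the values $v$ of its three variable occurrences and an auxiliary variable $z$. Its equations are $v^2=v$, $z=\bar l_1\bar l_2$ and $z\bar l_3=0$, where $\bar l_i\in\{v_i,1+v_i\}$ is the negation of the $i$-th literal.

Join each occurrence of a variable to its next occurrence, in cyclic order. Each vertex has three incoming and three outgoing arcs, so by K\"onig's theorem the arcs split into three permutations of $H^\ell$. Every permutation of $H^\ell$ is an efficiently computable product of $2\ell-1$ permutations that each change a single coordinate, in the directions $1,\dots,\ell,\dots,1$ \cite{Benes}. Take $c_j=6$ and give each hop its own label. Add equations stating that the value is copied along each path, from one occurrence to the next. The width is at most $16\ell s$, and the solutions encode the satisfying assignments. This gives (R$_0$), and (P$_0$) only requires that a solution exist.

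\medskip\noindent\underline{Step 2: A private check.}
Let $s'\in\{2s,5s\}$. Two families of polynomials $(f_h)_{h\in H}$ and $(g_h)_{h\in H}$, with $\deg f_h<s'$ and $\deg g_h<2s$, are \emph{compatible} if $f_{h'}(h)=g_h(h')$ for all $h,h'\in H$. An \emph{extension} is a polynomial $F(X,Y)$ with $\deg_XF<s'$, $\deg_YF<2s$, and
\[
F(X,h)=f_h(X),\qquad F(h,Y)=g_h(Y)\qquad(h\in H).
\]
Let $I\subset L$ with $|I|\le s$. Let $e_h$ be a polynomial of degree less than $2s$ that equals $1$ at $h$ and vanishes on $(H\cup I)\setminus\{h\}$. Then
\begin{equation}\label{eq:ext}
\sum_hf_h(X)e_h(Y)+\sum_he_h(X)g_h(Y)-\sum_{h,h'}f_{h'}(h)e_h(X)e_{h'}(Y)
\end{equation}
is an extension. If all $f_h$ and $g_h$ vanish on $I$, it vanishes whenever $X\in I$ or $Y\in I$. Applying this to the difference of two compatible pairs, we obtain the first of two facts.

\emph{(a) For a uniformly random extension $F$, the joint law of the rows $F(\alpha,\cdot)$ and columns $F(\cdot,\alpha)$, $\alpha\in I$, depends only on the values of the $f_h$ and $g_h$ on $I$.} It can be sampled by drawing $F$ uniformly among the polynomials of the stated degrees that have the required values on $I\times H$ and $H\times I$.

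\emph{(b) Let $G\subset L$ with $|G|\ge5s$. Suppose that in an array indexed by $L\times L$, the rows in $G$ are polynomials of degree less than $2s$ and the columns in $G$ are polynomials of degree less than $s'$. Then these rows and columns are those of a single $F$ with $\deg_XF<s'$ and $\deg_YF<2s$.} Indeed, interpolate $F$ from $2s$ of the columns in $G$. Each row in $G$ agrees with $F$ at $2s$ points, hence everywhere. Each column in $G$ then agrees with $F$ at $|G|\ge s'$ points, hence everywhere.

\medskip\noindent\underline{Step 3: From $\Sigma_{j-1}$ to $\Sigma_j$.}
We describe the new variables and equations together with the random solution of $\Sigma_j$ derived from that of $\Sigma_{j-1}$. Let $w$ be the width of $\Sigma_{j-1}$ and write its vertices as $(u,h,z)\in L^{j-1}\times H\times H^{\ell-j}$. The \emph{line} $(u,z)$, on which $h$ ranges over $H$, is replaced by the vertices $(u,\alpha,z)$, $\alpha\in L$.

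All views along a line are indexed in the same way. An entry is a private variable, or a label to or from the vertex obtained by giving a specified value to a specified coordinate. So each entry defines a vector in $\F^H$. A \emph{sharing} of this vector is a uniformly random polynomial of degree less than $2s$ that agrees with it on $H$. Its value at $\alpha$, called a \emph{share}, goes to the vertex $(u,\alpha,z)$. Any $s$ shares are independent and uniform, whatever the vector.

A label in a direction $i\ne j$ defines the same vector at its two ends. This vector is shared only once, and its shares become labels in direction $i$. All other shares become private variables. Distinct sharings are drawn independently.

On each line we run the check of Step 2 on the following compatible pairs.
\begin{enumerate}
\item[1.] For each of the $c_j$ arrays $v(h,h')$ of labels in direction $j$, take for $f_{h'}$ the sharing of $v(\cdot,h')$, for $g_h$ the sharing of $v(h,\cdot)$, and $s'=2s$.
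\item[2.] Group the other sharings of the line into families $(f_h)$ of size $s$, padded with zero polynomials. Take for $g_h$ a new independent sharing of $(f_{h'}(h))_{h'\in H}$, whose shares are additional private variables, and $s'=2s$.
\item[3.] Pad the lists of equations to length $w$. For each position in the list, let $Q_h=0$ be the equation at $(u,h,z)$. Interpolate its coefficients by polynomials in $h$ of degree less than $s$, and substitute the sharings for the variables. This gives a polynomial $E(X)$ of degree less than $5s$ that vanishes on $H$. Group these polynomials into families $(f_h)$ of size $s$, padded with zeros, and take $g_h=0$ and $s'=5s$.
\end{enumerate}
In all cases $f_h(\alpha)$ and $g_h(\alpha)$ are known polynomials of degree at most two in the shares held by $(u,\alpha,z)$.

For each check, draw an independent uniform extension $F$ and put the label $F(\alpha,\beta)$ on the pair $((u,\alpha,z),(u,\beta,z))$. These are the new labels in direction $j$. The vertex $(u,\alpha,z)$ sees row $\alpha$ and column $\alpha$ of each check. Its equations state that the row is a polynomial of degree less than $2s$ with value $f_h(\alpha)$ at each $h\in H$, and that the column is a polynomial of degree less than $s'$ with value $g_h(\alpha)$ at each $h\in H$. There are no other equations.

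A line has at most $5w/s$ checks. Each adds $12s$ labels and at most $10s$ equations to a vertex, and a vertex holds at most $3w$ shares. The new width is therefore at most $100w$.

\medskip\noindent\underline{Step 4: Proof of (R$_j$).}
Consider an assignment of $\Sigma_j$ with fewer than $(s/2)^j$ bad fibres. For $u\in L^{j-1}$, let $G_u$ be the set of $\alpha$ such that the fibre $(u,\alpha)$ is not bad. Call $u$ \emph{sound} if $|L\setminus G_u|<s/2$. Fewer than $(s/2)^{j-1}$ indices are unsound.

Let $u$ be sound and apply (b) to each check on a line $(u,z)$. The checks of types 1 and 2 show that the shares of each entry agree on $G_u$ with a polynomial of degree less than $2s$. We decode the entry as the restriction of this polynomial to $H$. A label in a direction $i\ne j$ that is decoded from two sound indices $u,u'$ receives the same value from both, because $|G_u\cap G_{u'}|\ge2s$. A label $v(h,h')$ in direction $j$ receives the value $F(h,h')$ from both of its ends. Variables that are not decoded are set to zero.

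Form $E(X)$ from the decoded polynomials, and let $F$ and $h'$ be the check of type 3 and the index to which it belongs. The polynomials $E$ and $F(\cdot,h')$ have degree less than $5s$ and agree on $G_u$, so they are equal. For $h\in H$, the polynomial $F(h,\cdot)$ vanishes on $G_u$, so it is zero. Hence $E(h)=0$, which is the old equation at $(u,h,z)$. No sound fibre is bad for the decoded assignment, and (R$_{j-1}$) applies.

\medskip\noindent\underline{Step 5: Proof of (P$_j$).}
Fix fewer than $(s/2)^j$ fibres of $\Sigma_j$. Let $I_u$ be the set of $\alpha$ such that $(u,\alpha)$ is among them, and call $u$ \emph{heavy} if $|I_u|\ge s/2$. By (P$_{j-1}$), we can sample the old views of all heavy fibres.

Each sharing belongs to at most two old fibres $u,u'$. If one of them is heavy, the shared vector is known and we sample the whole sharing. Otherwise the sharing is observed only on $I_u\cup I_{u'}$, a set of fewer than $s$ points. Its values there are uniform and independent of the old assignment and of the other sharings, and we sample them as such.

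Given the sharings, the checks are independent. For heavy $u$, all their inputs are known. For the other $u$, their inputs are known on $I_u$, and this suffices by (a). We have thus sampled the required views exactly, with one call to the previous sampler and polynomial additional work.

\medskip\noindent\underline{Step 6: Passing to bits.}
If $C_0$ is large, $\Sigma_\ell$ has width at most $s^{1.1}$. The equations of one vertex can then be verified by a Boolean circuit of fan-in two with fewer than $s^4$ inputs and gates. Take as coordinates the bits of all variables and the values of all gates. Take one constraint per gate, and one per circuit requiring acceptance. There are at most $(6s)^\ell s^4\le d$ coordinates and constraints, and we pad with unconstrained coordinates equal to $1$ under $\pi$. Each coordinate occurs in at most two circuits, hence in at most $s^5$ constraints.

The fibres of $\Sigma_\ell$ are single vertices. Each bad vertex forces a violated constraint in its own circuit, and in the random solution each coordinate is a function of one view. Since $D_0<(s/2)^\ell$, properties (R) and (P) follow from (R$_\ell$) and (P$_\ell$). \qed

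\subsection{The simulated mixture}

\begin{lemma}\label{lem:sim}
In Proposition \ref{prop:enc}, suppose that the formula is satisfiable. Let $1\le D\le D_0$ and $0<a\le1/10$. There is a probability measure $\bar\mu$ with at most $\sum_{i\le D}\binom di$ atoms, all of the form $a\xi$ with $\xi$ a solution, such that one can generate from the formula alone, in time $\poly(d)$, a point whose law is within total variation distance $(eda/D)^D$ of $P_{\bar\mu}$.
\end{lemma}

\begin{proof}
Apply Carath\'eodory's theorem to the vector of moments $\E_\pi\prod_{i\in S}\xi_i$, $1\le|S|\le D$. It gives a law $\pi'$ on at most $\sum_{i\le D}\binom di$ solutions, with the same marginals as $\pi$ on all sets of at most $D$ coordinates. Let $\bar\mu$ be the law of $a\xi$ under $\pi'$. We never need to compute it.

With $\phi$ the standard normal density,
\[
\phi(x-a\xi_i)=\tfrac12\big(\phi(x-a)+\phi(x+a)\big)\big(1+\xi_i\tanh(ax)\big).
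\]
A sample of $P_{\bar\mu}$ can therefore be generated as follows. Draw the moduli $\rho_i=|a+Z_i|$, and put $i$ in a set $S$ with probability $\tanh(a\rho_i)$, independently over $i$. Draw $\xi\sim\pi'$ independently. Give coordinate $i$ the sign $\xi_i$ if $i\in S$, and a uniform sign otherwise. When $|S|\le D$, property (P) supplies $\xi_S$; otherwise we return $0$. As $\Pr(i\in S)\le a\,\E|a+Z_i|\le a$, we have $\Pr(|S|>D)\le\binom dDa^D\le(eda/D)^D$.
\end{proof}

All our reductions run the given algorithm on simulated samples and stop it at its time bound $T$ or its sample bound. They map each returned atom to a string $\xi$, apply the decoder of (R), and accept if they find a satisfying assignment. They never accept an unsatisfiable formula, and they take time $\poly(T,d)$.

Finite precision causes no difficulty. The algorithm reads at most $T$ digits of each coordinate. The one-dimensional laws above have explicit densities, and for our values of $a$ they can be sampled to that precision, with error $2^{-T}$, in time $\poly(T,d)$.

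\subsection{Proof of Theorem \ref{thm:const}}

\noindent\underline{Step 1: Parameters.}
Consider a formula with $N$ clauses, $N$ large. Let $c_1=(\log C_0)^{-1/2}$ and $\ell=\lfloor c_1\sqrt{\log N}\rfloor$, and let $s$ be the least even integer with $s^\ell\ge N$. Then $s\ge C_0^\ell$ and $s^\ell\le2N$. Apply Proposition \ref{prop:enc} and Lemma \ref{lem:sim} with
\[
D=s^{\ell-1},\qquad r=\lfloor\ell/20\rfloor,\qquad a=s^{-r},\qquad k=s^{7D}.
\]
The measure $\bar\mu$ has at most $(ed/D)^D=(es^6)^D\le k$ atoms. Their squared norm is $s^{\ell+5-2r}\le D\le\log k$. Also $d\le(\log k)^{(\ell+5)/(\ell-1)}$, so the instance satisfies the restrictions of the theorem.

Since $\log k\le N$, we have $\sqrt{\log\log k}\le2\ell/c_1$. For $c=c_1/400$, the running time is thus at most
\[
T=k^{\ell/200}=s^{0.035\,\ell D},\qquad\text{and}\qquad\log T\le2N\ell(\log s)/s=o(N).
\]
The simulation error for $T$ samples is at most $T\,s^{(7-r)D}=o(1)$. If the formula is satisfiable, then with probability at least $2/3-o(1)$ the algorithm returns $\nu$ with $d_{\TV}(P_\nu,P_{\bar\mu})\le0.99$.

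\medskip\noindent\underline{Step 2: A test statistic.}
For $\sigma=\pm1$, set
\[
\theta_\sigma(x)=1+\frac{2\sigma e^{1/2}\sin x}{\sin a}+\frac{1-e^2\cos2x}{2\sin^2a}.
\]
Then $|\theta_\sigma|\le10a^{-2}$ and $\E\,\theta_\sigma(t_i+Z_i)=(1+\sigma\sin t_i/\sin a)^2$. For a constraint $C$, let $S_C$ be its set of coordinates and $\mathcal V_C\subset\{\pm1\}^{S_C}$ the set of patterns that violate it. Define
\[
G(x)=\sum_C\sum_{\sigma\in\mathcal V_C}\prod_{i\in S_C}\theta_{\sigma_i}(x_i),\qquad\text{so that}\qquad
\E\,G(t+Z)=\sum_C\sum_{\sigma\in\mathcal V_C}\prod_{i\in S_C}\Big(1+\sigma_i\frac{\sin t_i}{\sin a}\Big)^2 .
\]
If $t=a\xi$ with $\xi$ a solution, every product in the expectation contains a zero factor. For arbitrary $t$, compute a sign vector $\xi(t)$ with $\xi_i(t)\sin t_i\ge-(\sin a)/10$ for all $i$. Each constraint violated by $\xi(t)$ contributes at least $0.9^6>1/2$ to the expectation, and all other terms are nonnegative.

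The part of $G(t+Z)$ attached to one constraint is bounded by $8000a^{-6}$, and is independent of all but $3s^5$ of these parts. Uniformly in $t\in\R^d$, it follows that
\[
\frac{\operatorname{Var}G(t+Z)}{D^2}\le\frac{\CC\,d\,s^5a^{-12}}{D^2}=\CC\,s^{12+12r-\ell}=o(1).
\]

\medskip\noindent\underline{Step 3: Conclusion.}
By Chebyshev's inequality, $P_{\bar\mu}(G>D/4)=o(1)$. If $\xi(t)$ violated more than $D$ constraints for every atom $t$ of $\nu$, the same inequality would give $P_\nu(G>D/4)=1-o(1)$. This contradicts $d_{\TV}(P_\nu,P_{\bar\mu})\le0.99$. So some atom yields a satisfying assignment by (R). We have decided satisfiability in time $2^{o(N)}$, against $(\mathbf{A}_{\mathrm{ETH}})$. \qed

\subsection{Proof of Theorems \ref{thm:small} and \ref{thm:blasso}}

Put $\gamma(t)=e^{-\|t\|^2/2b^2}$. For a polynomial $Q(t)=\sum_\alpha Q_\alpha(t/b)^\alpha$, put $\|Q\|_*^2=\sum_\alpha\alpha!\,Q_\alpha^2$. Expanding \eqref{eq:K} in a power series gives
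$\|\Phi\nu\|_\HH^2=\sum_\alpha\frac1{\alpha!}\big(\int(t/b)^\alpha\gamma\,d\nu\big)^2$. By the Cauchy--Schwarz inequality, every finitely supported signed measure satisfies
\begin{equation}\label{eq:dual}
\Big|\int Q\gamma\,d\nu\Big|\le\|Q\|_*\,\|\Phi\nu\|_\HH .
\end{equation}

\begin{lemma}\label{lem:small}
In Lemma \ref{lem:sim}, let $12\le D\le D_0$, $k=d^{2D}$ and $a=k^{-1/12}$. Then $\bar\mu$ has at most $k$ atoms, all in the unit ball, and $k^{D/25}$ samples can be simulated with total error $o(1)$ as $d\to\infty$. Moreover, for large $d$, any finitely supported $\nu\ge0$ with $\|\Phi(\nu-\bar\mu)\|_\HH\le4/k$ has an atom whose sign vector is a solution.
\end{lemma}

\begin{proof}
We have $a\le d^{-2}$, so $a\sqrt d\le1$ and $(eda/D)^D\le a^{D/2}=k^{-D/24}$. This proves the first claims. Let
\[
Q(t)=\sum_C\sum_{\sigma\in\mathcal V_C}\prod_{i\in S_C}(1+\sigma_it_i/a)^2 .
\]
This polynomial vanishes on the atoms of $\bar\mu$. It is at least $1$ at any $t$ whose sign vector is not a solution, with the convention $\operatorname{sign}0=1$. Each factor has squared norm $1+4(b/a)^2+2(b/a)^4\le7(b/a)^4$, and the norm is multiplicative over distinct variables. Hence $\|Q\|_*\le\CC d^4a^{-6}$, and \eqref{eq:dual} gives
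\[
\int Q\gamma\,d\nu\le\CC d^4a^{6}=o(1),\qquad \int\gamma\,d\nu\ge e^{-1/6}-4/k\ge\tfrac12 .
\]
So $Q<1$ at some atom of $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Take $\ell=2$ and let $s$ be the least even integer with $s^2\ge N$. For large $N$ we have $d\le N^4$ and $D_0\ge\sqrt N$. By \eqref{eq:mmd} and Lemma \ref{lem:small}, an algorithm with error $1/k$ that uses at most $k^{D/25}$ samples and time $T$ decides satisfiability in time $\poly(T,d)$, with one-sided error. Let $c=1/600$.

For (i) and (iii), suppose that the algorithm uses at most $k^A$ samples, and take $D=25A$. Then $k\le N^{200A}$. If $T=\poly(k)$, we get $\mathsf{NP}=\mathsf{RP}$. If $T=\exp(k^{c/A})$, then $\log T\le N^{1/3}$, against $(\mathbf{A}_{\mathrm{ETH}})$.

For (ii), take $D=\lceil N^{1/3}\rceil$. Then $\log k\le8D\log N$ and $\log\log k\ge\frac13\log N$. Therefore $T\le k^{24cD}=k^{D/25}$, which also bounds the number of samples. Finally $\log T=O(D^2\log N)=o(N)$, against $(\mathbf{A}_{\mathrm{ETH}})$.
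\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:blasso}]
Fix $\ell\ge2$ and take the least even $s$ with $s^\ell\ge N$, so that $d=O(N^{1+5/\ell})$. Use Lemma \ref{lem:small} with $D=150$. It allows $n=k^6=d^{1800}$ samples, and then $\lambda=k^{-3}$.

By \eqref{eq:mmd}, $\|y-\Phi\bar\mu\|_\HH\le\CC\lambda$ with probability at least $0.99$. On this event, \eqref{eq:solver} gives $J(\nu)\le\lambda+\CC\lambda^2$. Hence
\[
\|\nu\|_{\TV}\le1+\CC\lambda,\qquad\|\Phi(\nu-\bar\mu)\|_\HH\le\CC\sqrt\lambda .
\]
We now control the negative part of $\nu=\nu^+-\nu^-$. Let $x(t)=(\|t\|^2-a^2d)/2b^2$, which is at least $-1/6$, and let $\chi=(1+x)e^{-x}$. Then $0\le\chi\le1$, and $\chi=1$ on the atoms of $\bar\mu$. Also $\chi=Q\gamma$ for a quadratic polynomial $Q$ with $\|Q\|_*\le\CC\sqrt d$. By \eqref{eq:dual},
\[
\|\nu^+\|_{\TV}\ge\int\chi\,d\nu\ge1-\CC\sqrt{d\lambda}.
\]
It follows that $\|\nu^-\|_{\TV}\le\CC\sqrt{d\lambda}$, and so $\|\Phi(\nu^+-\bar\mu)\|_\HH\le\CC\sqrt{d\lambda}\le4/k$ for large $d$. Lemma \ref{lem:small} applies to $\nu^+$, and the reduction succeeds with probability at least $1/2$. A polynomial-time solver thus gives $\mathsf{NP}=\mathsf{RP}$. For the second claim, choose $\ell$ with $(1+5/\ell)(1-\delta)<1$.
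\end{proof}

\subsection{Proof of Theorem \ref{thm:algo}}

\subsubsection{One scale}

\begin{lemma}\label{lem:guess}
Let $W\subset(\R^q)^{\otimes m}$, $q\ge2$, be a subspace of dimension at most $k$. There is a randomized routine $\textsc{Guess}(W)$, using $q^{O(m)}$ operations, whose output $\hat u\in\R^q$ satisfies
\[
\Pr\big(\|\hat u-u\|\le1/8\big)\ge\exp(-\CC mk^{1/m})
\]
for every unit vector $u$ with $\dist(u^{\otimes m},W)^2\le q^{-m}$.
\end{lemma}

\begin{proof}
Let $\Gamma=5k^{1/m}$, $\beta=1/16$ and $\tau=\beta^2/(6\Gamma)$. Let $\Pi_W$ be the orthogonal projector on $W$, and start from the matrix $\varrho=\Pi_W+q^{-m}I$, normalized to have trace one. Repeat the following at most $m$ times.
\begin{itemize}
\item Let $\sigma$ be the $q\times q$ partial trace of $\varrho$ over all tensor factors but the first. Let $E$ be spanned by the eigenvectors of $\sigma$ with eigenvalue greater than $\tau$. As $\sigma$ has trace one, $\dim E\le1/\tau$.
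\item With probability $1/2$, stop and return a uniform point of the unit ball of $E$.
\item Otherwise draw a standard Gaussian vector $g$ in $E^\perp$, and replace $\varrho$ by
$(g^\top\otimes I)\,\varrho\,(g\otimes I)/(g^\top\sigma g)$. This matrix has trace one and acts on one factor fewer.
\end{itemize}
If $g=0$, or if all factors have been used, return $0$.

When $\varrho$ acts on $i$ factors, its \emph{weight} is the largest $w$ such that $\varrho\succeq w\,u^{\otimes i}(u^{\otimes i})^\top$. The weight is at most $1$. For any tensor $z$,
\[
\langle u^{\otimes m},z\rangle^2\le2\|\Pi_Wz\|^2+2q^{-m}\|z\|^2,
\]
so the initial weight is at least $1/(2k+2)>\Gamma^{-m}$. A contraction by $g$ multiplies the weight by at least $\langle g,u\rangle^2/(g^\top\sigma g)$.

\emph{Case 1: $\|\Pi_{E^\perp}u\|\le\beta$.} The points of the unit ball of $E$ within distance $\beta$ of $\Pi_Eu$ contain a ball of radius $\beta/2$. With probability at least $\frac12(\beta/2)^{1/\tau}$, the routine therefore stops with $\|\hat u-u\|\le2\beta=1/8$.

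\emph{Case 2: $\|\Pi_{E^\perp}u\|>\beta$.} Let $v$ be the unit vector along $\Pi_{E^\perp}u$. Write $g=\zeta v+g'$, where $\zeta\sim\mathcal N(0,1)$ and $g'\perp v$ are independent. Since $\E\,g'^\top\sigma g'\le1$, the event $\{g'^\top\sigma g'\le2,\ \zeta^2\ge1/\tau\}$ has probability at least $e^{-\CC/\tau}$. On this event,
\[
\langle g,u\rangle^2\ge\beta^2\zeta^2,\qquad g^\top\sigma g\le2\tau\zeta^2+4\le6\tau\zeta^2,
\]
so the weight is multiplied by at least $\Gamma$.

In each round, with conditional probability at least $e^{-\CC\Gamma}$, the routine either stops successfully or multiplies the weight by at least $\Gamma$. The latter cannot happen $m$ times, since the weight would exceed $1$. The success probability is thus at least $e^{-\CC\Gamma m}$.
\end{proof}

\subsubsection{All scales}

\begin{proposition}\label{prop:cover}
Let $W\subset(\R^{\bar d+1})^{\otimes m}$ have dimension at most $k$, and let $0<\eta<R$. Suppose that $\|t\|\le R$ and
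\[
\dist(\psi(t),W)\le\delta_0:=\big(\eta/(3R\sqrt{\bar d+1})\big)^m .
\]
Then one run of the while loop of Algorithm \ref{algo} ends with $\|c-t\|\le\eta$ with probability at least $(2R/\eta)^{-\CC mk^{1/m}}$.
\end{proposition}

\begin{proof}
We have $\|c-t\|\le\rho$ at the start. Suppose that this holds at the beginning of an iteration. Let $u=(u_0,u')$ be the unit vector along $A_{c,\rho}(1,t)=(\rho,t-c)$. Since $\|A_{c,\rho}\|\le3R$ and $\|(\rho,t-c)\|\ge\rho>\eta$,
\[
\dist\big(u^{\otimes m},A_{c,\rho}^{\otimes m}W\big)\le(3R/\eta)^m\delta_0=(\bar d+1)^{-m/2}.
\]
By Lemma \ref{lem:guess}, $\|\hat u-u\|\le1/8$ with conditional probability at least $\exp(-\CC mk^{1/m})$. Now $u_0\ge1/\sqrt2$ and $\|u'\|\le u_0$. Hence $\hat u_0\ge1/2$ and
\[
\Big\|\frac{\hat u'}{\hat u_0}-\frac{u'}{u_0}\Big\|\le\frac{\|\hat u'-u'\|+|\hat u_0-u_0|\,\|u'\|/u_0}{\hat u_0}\le\frac12 .
\]
As $t=c+\rho u'/u_0$ and $\pi_\cX$ is $1$-Lipschitz, the new centre is within $\rho/2$ of $t$. There are at most $\log_2(2R/\eta)$ iterations.
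\end{proof}

\subsubsection{End of the proof}

Let $\theta=\eta^2=\eps^2/400$, and call $\bar t_j$ \emph{significant} if $\bar\omega_j\ge\omega_*:=\theta/(kR^2)$. Each probabilistic statement below holds with probability at least $0.99$.

By Lemma \ref{lem:moments}, $\poly(d,k,R,1/\eps)$ samples ensure that every significant mean is within $\eta$ of $V$. The projected samples follow a mixture on $V$ with identity covariance and means $\Pi_V\bar t_j$. By the same lemma, $k^2B^{O(m)}$ further samples ensure that $\dist(\psi(\Pi_V\bar t_j),W)\le\delta_0$ for every significant mean. Take
\[
p=\big\lceil(2R/\eta)^{\CC mk^{1/m}}\log(100k)\big\rceil .
\]
Proposition \ref{prop:cover} and a union bound show that every significant mean is within $2\eta$ of a particle.

Let $\nu^*$ be obtained from $\bar\mu$ by moving each atom to its nearest particle. The means that are not significant have total weight at most $\theta/R^2$ and move by at most $2R$. By joint convexity of the Kullback--Leibler divergence,
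\[
\KL(P_{\bar\mu}\|P_{\nu^*})\le\tfrac12(2\eta)^2+\tfrac12(2R)^2\,\theta/R^2=4\theta .
\]
Lemma \ref{lem:weights} gives $\E\,\KL(P_{\bar\mu}\|P_\nu)\le8\theta$, conditionally on such particles. By the inequalities of Markov and Pinsker, $d_{\TV}(P_\nu,P_{\bar\mu})\le\sqrt{400\theta}=\eps$.

Each particle costs $(\bar d+1)^{O(m)}\log(2R/\eta)$ operations, and the weights cost $d\cdot\poly(p/\eps)$. Since $\log k\le mk^{1/m}$, the stated bounds on $p$ and on the number of operations follow. For $R=O(1)$, the weights need $O(\eps^{-4}\log p)=\poly(k/\eps)$ samples, which proves the last claim. \qed

\appendix
\section{Technical lemmas}\label{s:app}

The first lemma is the usual spectral step, as in \cite{VW,DK20}.

\begin{lemma}\label{lem:moments}
Let $\bar\mu$ have at most $k$ atoms in the ball of radius $R$ of $\R^q$. Let $\psi(t)=(1,t)^{\otimes m}$, or $\psi(t)=t$ with $m=1$. From $\CC\,\omega_*^{-2}\delta^{-4}\big((q+1)(R^2+2m)\big)^{2m}$ samples one can estimate $M=\int\psi\psi^\top d\bar\mu$ so that, with probability at least $0.99$, the span $W$ of the $k$ leading eigenvectors of the estimate satisfies $\dist(\psi(\bar t_j),W)\le\delta$ whenever $\bar\omega_j\ge\omega_*$.
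\end{lemma}

\begin{proof}
The Hermite polynomials satisfy $\E\,\mathrm{He}_i(x+Z)=x^i$ and
\[
\E\,\mathrm{He}_i(x+Z)^2=\sum_{l\le i}\binom il^2l!\,x^{2(i-l)}\le(x^2+i)^i .
\]
Each entry of $M$ is a moment of $\bar\mu$ of order at most $2m$. A product of Hermite polynomials estimates it without bias, with second moment at most $(R^2+2m)^{2m}$. There are at most $(q+1)^{2m}$ entries. By Markov's inequality, the empirical mean $\widehat M$ satisfies $\|\widehat M-M\|_F\le\zeta:=\omega_*\delta^2/2$ with probability at least $0.99$.

As $M$ has rank at most $k$, Weyl's inequality gives $z^\top\widehat Mz\le\zeta$ for every unit vector $z\perp W$. Therefore $\bar\omega_j\langle\psi(\bar t_j),z\rangle^2\le z^\top Mz\le2\zeta$.
\end{proof}

The second lemma uses a variant of the multiplicative update of \cite{OLL}.

\begin{lemma}\label{lem:weights}
Let $t_1,\dots,t_p\in\cX$, $0<\theta\le1/2$ and $\Lambda=\min\{(p/\theta)^2,e^{16R^2}\}$. From $n=\lceil\Lambda\theta^{-2}\log(2p)\rceil$ samples one can compute, in $O(npd)$ operations, a probability measure $\nu$ on these points such that
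\[
\E\,\KL(P_{\bar\mu}\|P_\nu)\le\KL(P_{\bar\mu}\|P_{\nu^*})+4\theta
\]
for every probability measure $\nu^*$ on the same points.
\end{lemma}

\begin{proof}
Let $\phi_i$ be the density of $\mathcal N(t_i,I_d)$ and $\alpha=\theta/\Lambda$. Start from $\omega^1_i=1/p$, and for $l=1,\dots,n$ set
\[
\nu_l=\sum_i\Big((1-\theta)\omega_i^l+\frac\theta p\Big)\delta_{t_i},\qquad
g_{l,i}=\frac{\phi_i(X_l)}{P_{\nu_l}(X_l)},\qquad
\omega_i^{l+1}=\frac{\omega_i^l(1+\alpha g_{l,i})}{1+\alpha\sum_{i'}\omega_{i'}^lg_{l,i'}} .
\]
Return $\nu=\frac1n\sum_l\nu_l$.

We have $g_{l,i}\le p/\theta$. By convexity of $x\mapsto x^{-2}$, the expectation $\E g_{l,i}^2$ is also at most the maximum, over $i'$ and $j$, of
\[
\E\Big[\frac{\phi_i}{\phi_{i'}}(\bar t_j+Z)^2\Big]=\exp\Big(2\Big\langle t_i-t_{i'},\bar t_j-\frac{t_i+t_{i'}}2\Big\rangle+2\|t_i-t_{i'}\|^2\Big)\le e^{16R^2}.
\]
Hence $\E g_{l,i}^2\le\Lambda$. Moreover $\sum_i\omega_i^lg_{l,i}\le1/(1-\theta)\le1+2\theta$. Using $\omega_i^{n+1}\le1$ and $x-x^2/2\le\log(1+x)\le x$ for $x\ge0$, we get
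\[
\log p\ge\sum_{l=1}^n\big(\alpha g_{l,i}-\alpha^2g_{l,i}^2/2-\alpha(1+2\theta)\big).
\]
Taking expectations yields $\frac1n\sum_l\E g_{l,i}\le1+4\theta$ for each $i$. Average this over $i$ with the weights of $\nu^*$ and use $\log x\le x-1$:
\[
\frac1n\sum_l\E\log\frac{P_{\nu^*}(X_l)}{P_{\nu_l}(X_l)}\le4\theta .
\]
Since $X_l$ is independent of $\nu_l$, the left side equals $\frac1n\sum_l\E\,\KL(P_{\bar\mu}\|P_{\nu_l})-\KL(P_{\bar\mu}\|P_{\nu^*})$. Convexity of the divergence in its second argument concludes the proof.
\end{proof}

\end{document}
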